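\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.4in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{propa}[thma]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\DeclareMathOperator{\Heis}{Heis}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\dl}{dl}

\title{Subgroups of finitely presented solvable groups:\\ wreath products and free solvable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every iterated wreath product of cyclic groups embeds in a finitely presented solvable group. The same follows for free solvable groups of any derived length and at most countable rank. Hence every countable solvable group is a quotient of a subgroup of a finitely presented solvable group. The proof uses two devices with analogues in the $\Sigma$-theory of locally compact groups: raising valuations, and reducing an infinite family of relations to finitely many models by compactness. A commutation criterion based on the finite Fourier transform allows us to iterate the construction.
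\end{abstract}

\tableofcontents

\section{Introduction}

Baumslag \cite{Bau73} and Remeslennikov \cite{Rem73} proved that every finitely generated metabelian group embeds in a finitely presented metabelian group. Thomson \cite{Tho77} obtained the analogous theorem for solvable linear groups. It is a long-standing problem to decide which other solvable groups embed in finitely presented solvable groups; see \cite{Str84} and \cite[Chapter~11]{LR04} for background.

The first test cases are $\ZZ\wr(\ZZ\wr\ZZ)$ and the free solvable groups of derived length~$3$. Higman's theorem \cite{Hig61} embeds them in finitely presented groups, but it does not preserve solvability. The finitely presented solvable groups of Abels \cite{Abe79} and Kharlampovich \cite{Kha81} are nilpotent-by-abelian, and those of Robinson--Strebel \cite{RS82} and Strebel \cite{Str14} are abelian-by-nilpotent, so they contain neither test case. As far as we know, both cases have remained open. We settle them together with their analogues in every derived length.

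All wreath products are restricted and regular, so $B\wr S=(\bigoplus_S B)\rtimes S$.

\begin{thma}\label{thma:main}
If $B_1,\ldots,B_d$ are cyclic groups, finite or infinite, then
\[
B_d\wr\bigl(B_{d-1}\wr(\cdots\wr(B_2\wr B_1)\cdots)\bigr)
\]
embeds in a finitely presented solvable group of derived length at most $7d$.
\end{thma}
This is proved as Theorem~\ref{thm:main}.

Two steps of our proof have analogues in the work of Bux--Hartmann--Quintanilha \cite{BHQ24} on $\Sigma$-invariants of locally compact groups. In \cite[Section~11]{BHQ24} a large chain is shrunk by finitely many rules, each of which raises a valuation. That device goes back to Bieri--Strebel \cite{BS80} and Bieri--Renz \cite{BR88}. In \cite[Section~8]{BHQ24} infinitely many fillings are reduced to finitely many models by covering a compact space. We apply similar devices to relations instead of chains. No theorem of \cite{BHQ24} is assumed.

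The induction needs a module as well as a group. For a vector space $A$ over $\FF_p$, let $\Heis(A)$ be the Heisenberg group with abelianization $A\oplus A$ and commutator subgroup $A\otimes A$. Suppose that a solvable group $D$ acts linearly on $A$, and that $p$ is odd with $p\equiv2\pmod 3$. We call $(D,A)$ \emph{admissible} if $\Heis(A^n)\rtimes D$ is finitely presented for every $n$. Raising valuations gives the basic example.

\begin{propa}\label{propa:val}
Let $\ell\equiv 2\pmod 3$ be an odd prime. Let $R=\FF_\ell[t,t^{-1},(t-1)^{-1},(t-2)^{-1}]$ and $T=\langle t,t-1,t-2\rangle\le R^\times$. Then $(T,R)$ is admissible.
\end{propa}
See Proposition~\ref{prop:val} for the proof.

The central step replaces a module by its group algebra. A nontrivial permutational wreath product can be finitely presented only if the action has finitely many orbits on pairs \cite{Cor06}. Lemma~\ref{lem:crit} is a linear substitute for this condition, and a nilpotent group of operators suffices to satisfy it.

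\begin{thma}\label{thma:exp}
Let $(D,A)$ and $(T,E)$ be admissible pairs of characteristics $p$ and $\ell$, where $\ell\equiv1\pmod p$. Put $D'=(\Heis(A)^2\times A)\rtimes D$ and $W=\FF_\ell^{p^2}$. Then $(D'\times T,\ \FF_\ell[A]\otimes W\otimes E)$ is admissible for a suitable action.
\end{thma}
The action is described in Section~\ref{sec:exp}, and the statement is Theorem~\ref{thm:exp}.

The dual $X=\Hom(A,\FF_p)$ is a compact totally disconnected space. We write $C(X,\Phi)$ for the group of locally constant maps from $X$ to a group $\Phi$. The compactness argument gives the next result, which is our source of torsion-free layers.

\begin{thma}\label{thma:compact}
In the setting of Theorem~\ref{thma:exp}, the group $C(X,W*W)\rtimes D'$ is finitely presented.
\end{thma}
This is Theorem~\ref{thm:compact}.

Finally, Theorem~\ref{thma:main} and the Magnus embedding yield the following application.

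\begin{thma}\label{thma:free}
For every $d\ge1$ there is a finitely presented solvable group $G_d$ such that:
\begin{enumerate}
\item $G_d$ contains the free solvable group of derived length $d$ and countably infinite rank;
\item every countable solvable group of derived length at most $d$ is a quotient of a subgroup of $G_d$;
\item every subgroup of finite index in $G_d$ has Fitting length at least $d$.
\end{enumerate}
\end{thma}
We prove this as Theorem~\ref{thm:free}. We do not settle whether \emph{every} finitely generated, recursively presented solvable group embeds in a finitely presented solvable group.

\section{Definition and basic properties}

Here we define admissible pairs and record two lemmas on presentations.

We write $[g,h]=ghg^{-1}h^{-1}$, and $\dl(G)$ is the derived length of $G$. The following standard facts are used freely.
\begin{itemize}
\item Retracts and finite direct products of finitely presented groups are finitely presented.
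\item An amalgam of two finitely presented groups over a finitely generated subgroup is finitely presented.
\item If $G$ is finitely generated and $G/\langle\!\langle Y\rangle\!\rangle$ is finitely presented, then a finite subset of $Y$ has the same normal closure as $Y$.
\end{itemize}

Let $A$ be a vector space over $\FF_p$. The group $\Heis(A)$ is generated by two copies $x(A)$ and $y(A)$ of the additive group of $A$, subject to the condition that all commutators $[x(a),y(b)]$ are central. It is nilpotent of class at most $2$, it is functorial in $A$, and it is finite when $A$ is. If $(a_i)$ is a basis of $A$, then $\Heis(A)$ has generators $x_i=x(a_i)$, $y_i=y(a_i)$ and defining relators
\begin{equation}\label{eq:heis}
x_i^p,\quad y_i^p,\quad [x_i,x_j],\quad [y_i,y_j],\quad [[x_i,y_j],x_m],\quad [[x_i,y_j],y_m].
\end{equation}
Each relator involves at most three basis vectors.

\begin{dfn}
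A prime $p$ is \emph{good} if it is odd and $p\equiv2\pmod3$. An \emph{admissible pair of characteristic $p$}, for $p$ good, consists of a solvable group $D$ and an $\FF_p[D]$-module $A$ such that $\Heis(A^n)\rtimes D$ is finitely presented for all $n\ge1$.
\end{dfn}

The pair $(1,\FF_p)$ is admissible. If $(D,A)$ is admissible, then so is $(D,A^n)$.

\begin{lem}\label{lem:products}
If $(D,A)$ is admissible, then $A$ is a finitely generated module, and $(\Heis(A)^i\times A^j)\rtimes D$ is finitely presented for all $i,j\ge0$.
\end{lem}
\begin{proof}
The groups $D$ and $A^n\rtimes D$ are retracts of $\Heis(A^n)\rtimes D$, so they are finitely presented. The $A$-components of finitely many generators of $A\rtimes D$ generate $A$ as a module.

The group $(A*A)\rtimes D$ is finitely generated and $A^2\rtimes D$ is finitely presented. So, in the presence of $D$, finitely many commutator relations force two copies of $A$ to commute.

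Let $N$ be the free product of $i$ copies of $\Heis(A)$ and $j$ copies of $A$. Then $N\rtimes D$ is an iterated amalgam over $D$, hence finitely presented. The direct product is obtained from $N$ by making finitely many pairs of copies of $A$ commute.
\end{proof}

\begin{lem}\label{lem:enlarge}
Let a finitely presented group $D_1$ act on a group $N$, and let $C\le D_0\le D_1$. Suppose that:
\begin{enumerate}
\item $N\rtimes D_0$ is finitely presented;
\item $N$ is generated by finitely many $C$-orbits;
\item $D_1$ is generated by $D_0$ and finitely many elements that centralize $C$.
\end{enumerate}
Then $N\rtimes D_1$ is finitely presented.
\end{lem}
\begin{proof}
The amalgam $(N\rtimes D_0)*_{D_0}D_1$ is finitely presented. Let $g$ range over the elements in condition 3 and their inverses, and let $\nu$ range over representatives of the orbits in condition 2. Add the finitely many relations $g\nu g^{-1}=g\cdot\nu$. Conjugation by $c\in C$ gives the same relation for $c\cdot\nu$. Hence it holds for all elements of $N$, and the resulting group is $N\rtimes D_1$.
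\end{proof}

\section{Raising valuations}

The purpose of this section is Proposition~\ref{propa:val}.

Let $\ell$ be a good prime, and put
\[
R=\FF_\ell[t,t^{-1},(t-1)^{-1},(t-2)^{-1}],\qquad T=\langle t,t-1,t-2\rangle\cong\ZZ^3.
\]
Let $v_1,v_2,v_3,v_4$ be the valuations of $\FF_\ell(t)$ at $0,1,2,\infty$. Let $e_1,\ldots,e_4$ be the standard basis of $\ZZ^4$. For $d\in\ZZ^4$ put $|d|=d_1+d_2+d_3+d_4$ and
\[
R_d:=\{f\in R\mid v_i(f)\ge -d_i\text{ for }i=1,\ldots,4\}.
\]
The elements of $R_d$ are the functions $t^{-d_1}(t-1)^{-d_2}(t-2)^{-d_3}g$, where $g$ is a polynomial of degree at most $|d|$. The $R_d$ form a directed system of finite subspaces with union $R$, and $R_d=0$ for $|d|<0$. The group $T$ acts on this system by translating indices. It is simply transitive on the indices with a given value of $|d|$.

\begin{prop}\label{prop:val}
The pair $(T,R)$ is admissible.
\end{prop}
Compare \cite{BS80,Bux97} for the metabelian group $R\rtimes T$.
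\begin{proof}
Fix $n$. Let $N$ be the colimit of the finite groups $\Heis(R_d^n)$ over the poset of all $d$ with $|d|\le2$. There are three $T$-orbits of indices with $R_d\neq0$ in this poset, and finitely many orbits of the corresponding inclusions $R_{d-e_i}\subseteq R_d$. So $N\rtimes T$ is finitely presented. We show that the natural map $N\to\Heis(R^n)$ is an isomorphism.

We construct homomorphisms $\eta_d:\Heis(R_d^n)\to N$, compatible with all inclusions, by induction on $|d|$. For $|d|\le2$ we take the canonical maps.

Let $|d|\ge3$. The subspaces $R_{d-e_i}$ are the kernels of four linear forms on $R_d$, namely $g(0)$, $g(1)$, $g(2)$ and the coefficient of $t^{|d|}$ in $g$. These forms are linearly independent. Extend a basis of their common kernel by four vectors dual to the forms, and take the resulting basis in each coordinate of $R_d^n$. Then:
\begin{itemize}
\item each basis vector lies in at least three of the four spaces $R_{d-e_i}^n$;
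\item each $R_{d-e_i}^n$ is spanned by basis vectors.
\end{itemize}

For a basis vector $r$, define $\eta_d$ on $x(r)$ and $y(r)$ by means of any $\eta_{d-e_i}$ with $r\in R_{d-e_i}^n$. The choice of $i$ does not matter, since $R_{d-e_i}\cap R_{d-e_j}=R_{d-e_i-e_j}$ for $i\ne j$.

A relator in \eqref{eq:heis} involves at most three basis vectors. So the lower bound on one of the four valuations can be raised for all of them at once: they lie in a common $R_{d-e_i}^n$. Hence the relator maps to $1$. This defines $\eta_d$, and $\eta_d$ extends every $\eta_{d-e_i}$.

In the direct limit we get a homomorphism $\Heis(R^n)\to N$. It is inverse to the natural map, as one sees on generators.
\end{proof}

\section{A criterion for commutation}

In this section we show that two abelian subgroups commute if enough pairs of eigenvectors do.

Let $p$ be an odd prime and let $\ell\equiv1\pmod p$ be a prime. Put $k=\FF_\ell$ and fix $\zeta\in k^\times$ of order $p$. A $k$-linear operator $\theta$ with $\theta^p=1$ is diagonalizable. We say that a vector $u$ has \emph{$\theta$-weight} $c\in\FF_p$ if $\theta u=\zeta^cu$.

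\begin{lem}\label{lem:crit}
Let $E,E'$ be $k$-vector spaces. Let $\sigma,\tau\in\GL(E)$ and $\sigma',\tau'\in\GL(E')$ have order dividing $p$. Suppose that
\[
\sigma\tau=z\,\tau\sigma,\qquad \sigma'\tau'=z'\,\tau'\sigma'
\]
for scalars $z,z'\in k^\times$ with $zz'\ne1$. Let $\varphi:E\to G$ and $\psi:E'\to G$ be homomorphisms from the additive groups to a group $G$.

For each $(\theta,\theta')\in\{(\sigma,\sigma'),(\tau,\tau')\}$, assume that $\varphi(u)$ and $\psi(u')$ commute whenever $u$ has $\theta$-weight $c$ and $u'$ has $\theta'$-weight $c'$ with $c+c'\ne0$. Then $\varphi(E)$ and $\psi(E')$ commute.
\end{lem}
\begin{proof}
We may assume that the two images generate $G$ and, by symmetry, that $z\ne1$. Put $\bar G=G/Z(G)$, and let $\bar\varphi:E\to\bar G$ be the induced map.

First we show that $\bar\varphi(E)$ is central in $\bar G$. Let $P_c$ be the projection of $E$ onto its subspace of $\sigma$-weight $c$. Let $G_c$ be generated by $\varphi(P_cE)$ and by the images of the vectors of $\sigma'$-weight $-c$. The subgroups $G_c$ generate $G$, and they commute pairwise by hypothesis. If a product $\prod_cg_c$ with $g_c\in G_c$ is central, then each $g_c$ is central. So $\bar G$ is the direct product of the images of the $G_c$. The projections $\pi_c:\bar G\to\bar G$ onto the factors satisfy
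\[
\pi_c\circ\bar\varphi=\bar\varphi\circ P_c,\qquad [\pi_cg,h]=\pi_c[g,h]=[g,\pi_ch].
\]
In the same way $\tau$ and $\tau'$ give projections $Q_d$ of $E$ and $\rho_d$ of $\bar G$. For $g,h\in\bar G$ we obtain
\[
[\pi_c\rho_dg,h]=[\rho_dg,\pi_ch]=\rho_d[g,\pi_ch]=\rho_d[\pi_cg,h]=[\rho_d\pi_cg,h].
\]
Thus $\pi_c\rho_dg$ and $\rho_d\pi_cg$ agree modulo $Z(\bar G)$. So $\bar\varphi$ maps the image of $P_cQ_d-Q_dP_c$ into $Z(\bar G)$. The operator
\[
\sum_{c,d}\zeta^{c+d}(P_cQ_d-Q_dP_c)=\sigma\tau-\tau\sigma=(z-1)\tau\sigma
\]
is invertible. Hence $\bar\varphi(E)\le Z(\bar G)$.

It follows that $\beta(u,u'):=[\varphi(u),\psi(u')]$ lies in $Z(G)$ and is additive in each variable. Its values generate an elementary abelian $\ell$-group, which we write additively. Then $\beta$ is $k$-bilinear. Checking on eigenvectors, the hypothesis gives
\[
\beta(\sigma u,\sigma'u')=\beta(u,u')=\beta(\tau u,\tau'u').
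\]
Therefore
\[
\beta(u,u')=\beta(\sigma\tau u,\sigma'\tau'u')=zz'\,\beta(\tau\sigma u,\tau'\sigma'u')=zz'\,\beta(u,u').
\]
Since $zz'\ne1$, the map $\beta$ is zero.
\end{proof}

\begin{rem}
The comparison of two direct decompositions modulo the center is classical in the theory of the Krull--Remak--Schmidt theorem. The last step is the usual argument that operators which commute up to a nontrivial scalar have no common eigenvector.
\end{rem}

\begin{cor}\label{cor:crit}
Let $\sigma,\tau\in\GL(U)$ satisfy $\sigma^p=\tau^p=1$ and $\sigma\tau=\zeta\tau\sigma$. Let $\varphi,\psi:U\to G$ be homomorphisms. For each $\theta\in\{\sigma,\tau\}$, assume that $\varphi(u)$ and $\psi(u')$ commute whenever $u$ and $u'$ have different $\theta$-weights. Then $\varphi(U)$ and $\psi(U)$ commute.
\end{cor}
\begin{proof}
Apply Lemma~\ref{lem:crit} with $\sigma'=\sigma^{-1}$ and $\tau'=\tau^{-1}$. Then $z=z'=\zeta$, and $\zeta^2\ne1$.
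\end{proof}

\section{Group algebras of admissible modules}\label{sec:exp}

We now turn to Theorem~\ref{thma:exp}.

From here through Theorem~\ref{thm:step}, $(D,A)$ is an admissible pair of characteristic $p$, and $\ell\equiv1\pmod p$ is a good prime. Such primes $\ell$ exist by Dirichlet's theorem. We keep the notation $k$ and $\zeta$.

The space $X=\Hom(A,\FF_p)$ is compact in the topology of pointwise convergence, and $D$ acts on it by $(d\xi)(a)=\xi(d^{-1}a)$. For $f\in A$ let $[f]\in C(X,k)$ be the function $\xi\mapsto\zeta^{\xi(f)}$. These functions form a basis of $C(X,k)$, by Fourier inversion on the finite subspaces of $A$. Thus $C(X,k)=k[A]$, and $d\cdot[f]=[df]$.

On $k^p$, with basis $(\epsilon_j)_{j\in\FF_p}$, define $\sigma\epsilon_j=\zeta^j\epsilon_j$ and $\tau\epsilon_j=\epsilon_{j+1}$. Then $\sigma\tau=\zeta\tau\sigma$. Put $W=k^p\otimes k^p$, and let $\sigma_i,\tau_i$ act as $\sigma,\tau$ on the $i$th factor. These four operators generate a finite group $K\le\GL(W)$, which contains the scalar $\zeta$.

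Define
\[
P:=\Heis(A)^2\times A,\qquad D':=P\rtimes D.
\]
The group $D'$ is finitely presented by Lemma~\ref{lem:products}, and $\dl(D')\le\dl(D)+2$. We denote the elements $x(a),y(a)$ of the $i$th Heisenberg factor by $\sigma_i(a),\tau_i(a)$. We denote the elements of the central factor $A$ by $\iota(a)$.

There is a $D$-equivariant homomorphism $P\to C(X,K)$ given by
\[
\iota(a)\mapsto\bigl(\xi\mapsto\zeta^{\xi(a)}\bigr),\qquad
\theta(a)\mapsto\bigl(\xi\mapsto\theta^{\xi(a)}\bigr)\quad\text{for }\theta\in\{\sigma_1,\tau_1,\sigma_2,\tau_2\}.
\]
Indeed, operators on different tensor factors commute, and $[\sigma_i,\tau_i]$ is scalar. So $D'$ acts on $C(X,\Phi)$ whenever $K$ acts on a group $\Phi$. For a $k$-vector space $E$ and $U=W\otimes E$, the action on $C(X,U)=k[A]\otimes U$ is
\begin{equation}\label{eq:action}
\iota(a)([f]\otimes u)=[f+a]\otimes u,\qquad
\theta(a)([f]\otimes u)=[f+ca]\otimes u,
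\end{equation}
where in the second formula $u$ has $\theta$-weight $c$.

\begin{rem}
By \eqref{eq:action}, two vectors of different weights can be translated independently through $A$. So a single relation between them has conjugates in all relative positions. The same use of independent conjugation is familiar from presentations of Steinberg groups and of the groups in \cite{Abe79}. Lemma~\ref{lem:crit} takes care of the vectors that cannot be separated in this way.
\end{rem}

\begin{thm}\label{thm:exp}
Let $(T,E)$ be any admissible pair of characteristic $\ell$, and let $M=C(X,W\otimes E)$. Then $(D'\times T,M)$ is admissible.
\end{thm}
\begin{proof}
Replacing $E$ by $E^n$ replaces $M$ by $M^n$. So it suffices to show that $\Heis(M)\rtimes(D'\times T)$ is finitely presented.

Put $U=W\otimes E\cong E^{p^2}$. Let $G$ be the free product of the finitely presented groups $D'$ and $\Heis(U)\rtimes T$, modulo the following relations:
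\begin{enumerate}
\item $T$ commutes with $D'$;
\item $D$ commutes with $\Heis(U)\rtimes T$;
\item $\theta(a)\iota(-ca)$ commutes with $x(u)$ and $y(u)$ for all $a\in A$, each of the four operators $\theta$, and all $u\in U$ of $\theta$-weight $c$.
\end{enumerate}
The first two families concern finitely generated groups, so finitely many relations suffice for them. In the third, it suffices to take $a$ in a finite set of module generators of $A$, and $u$ in a finite set of generators of the weight space as a $T$-module. The other instances follow by conjugating with $D$ and $T$ and taking products. Hence $G$ is finitely presented.

By \eqref{eq:action} there is a natural map $G\to\Heis(M)\rtimes(D'\times T)$ that sends $U$ to the constant functions. We show that it is an isomorphism.

For $f\in A$ put $x_f(u)=\iota(f)x(u)\iota(f)^{-1}$ and $y_f(u)=\iota(f)y(u)\iota(f)^{-1}$. Conjugation by $d\in D$ sends $x_f(u)$ to $x_{df}(u)$, and conjugation by $t\in T$ sends it to $x_f(tu)$. Since $\iota(A)$ is central in $P$, we also have
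\begin{equation}\label{eq:move}
\theta(a)\,x_f(u)\,\theta(a)^{-1}=x_{f+ca}(u)\qquad\text{if $u$ has $\theta$-weight $c$.}
\end{equation}
The same formulas hold for $y$. So the subgroup $N$ generated by all $x_f(U)$ and $y_f(U)$ is normal, and $G=N\rtimes(D'\times T)$.

\emph{Step 1: the groups $x_f(U)$ commute with each other, and so do the groups $y_f(U)$.}
Let $\theta\in\{\sigma_1,\tau_1\}$, and let $u,u'$ have $\theta$-weights $c\ne c'$. Given $f,g\in A$, choose $a,b\in A$ with $f=b+ca$ and $g=b+c'a$. By \eqref{eq:move}, the element $\iota(b)\theta(a)$ conjugates the commuting pair $x(u),x(u')$ to the pair $x_f(u),x_g(u')$. Now Corollary~\ref{cor:crit} applies to $x_f$ and $x_g$. The argument for $y$ is identical.

\emph{Step 2: if $\theta\in\{\sigma_1,\tau_1\}$ and $u_2,u_3$ have different $\theta$-weights, then $[x_g(u_2),y_h(u_3)]$ is central in $N$ for all $g,h\in A$.}
Let $U_c$ be the subspace of $\theta$-weight $c$. Fix $f,g,h\in A$ and $c_1,c_2,c_3\in\FF_p$ with $c_2\ne c_3$. As in Step 1, one element of $P$ conjugates $x|_{U_{c_2}}$ to $x_g|_{U_{c_2}}$ and $y|_{U_{c_3}}$ to $y_h|_{U_{c_3}}$. Commutators in $\Heis(U)$ are central and bi-additive, so we get a homomorphism
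\[
\psi:U_{c_2}\otimes U_{c_3}\to N,\qquad u_2\otimes u_3\mapsto[x_g(u_2),y_h(u_3)].
\]
Let $\varphi$ be the restriction of $x_f$ to $U_{c_1}$. We verify the hypotheses of Lemma~\ref{lem:crit} for $\varphi$ and $\psi$.

Put $(\lambda_1,\lambda_2,\lambda_3)=(c_2-c_3,\ c_3-c_1,\ c_1-c_2)$. Then $\lambda_1\neq0$, and
\[
\lambda_1^2+\lambda_2^2+\lambda_3^2=2(\lambda_1^2+\lambda_1\lambda_2+\lambda_2^2)\ne0,
\]
because $p$ is odd and $p\equiv 2\pmod 3$. The operators $\sigma_2$ and $\tau_2$ preserve each $U_c$. We use $\sigma_2^{\lambda_1}$ and $\tau_2^{\lambda_1}$ on $U_{c_1}$, and we use $\sigma_2^{\lambda_2}\otimes\sigma_2^{\lambda_3}$ and $\tau_2^{\lambda_2}\otimes\tau_2^{\lambda_3}$ on $U_{c_2}\otimes U_{c_3}$. For these operators,
\[
zz'=\zeta^{\lambda_1^2+\lambda_2^2+\lambda_3^2}\ne1.
\]

Let $\vartheta\in\{\sigma_2,\tau_2\}$, and let $u_i\in U_{c_i}$ have $\vartheta$-weight $m_i$, where $\sum_i\lambda_im_i\ne0$. Up to sign, this sum is the determinant of the matrix with rows $(1,c_i,m_i)$. So there are $b,a,a'\in A$ with
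\[
(f,g,h)=(b+c_ia+m_ia')_{i=1,2,3}.
\]
By \eqref{eq:move}, the element $\iota(b)\theta(a)\vartheta(a')$ conjugates $x(u_1),x(u_2),y(u_3)$ to $x_f(u_1),x_g(u_2),y_h(u_3)$. Hence $\varphi(u_1)$ commutes with $\psi(u_2\otimes u_3)$. Each weight space of $\vartheta^{\lambda_2}\otimes\vartheta^{\lambda_3}$ is spanned by tensor products of eigenvectors of $\vartheta$, so the hypotheses of Lemma~\ref{lem:crit} hold.

Thus the image of $\psi$ commutes with $x_f(U_{c_1})$. The same proof works for $y_f(U_{c_1})$. Since $f$ and $c_1$ were arbitrary, the image of $\psi$ is central in $N$.

\emph{Step 3: conclusion.}
By Step 2, Corollary~\ref{cor:crit} applies to the maps $U\to N/Z(N)$ induced by $x_g$ and $y_h$. So all commutators $[x_g(u),y_h(u')]$ are central in $N$. Together with Step 1, this shows that
\[
x([f]\otimes u)\mapsto x_f(u),\qquad y([f]\otimes u)\mapsto y_f(u)
\]
defines a homomorphism $\Heis(M)\to N$. It is inverse to the natural map $N\to\Heis(M)$.
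\end{proof}

\section{Groups of locally constant functions}

Here we deduce Theorem~\ref{thma:compact} from the compactness of $X$.

Let $\Phi=W*W$ be the free product of two copies of the additive group $W$, with $K$ acting on both. We write $w'$ and $w''$ for the two copies of $w\in W$. For $g\in\Phi$ and a clopen set $Y\subseteq X$, let $g_Y\in C(X,\Phi)$ be the function with value $g$ on $Y$ and value $1$ elsewhere.

\begin{thm}\label{thm:compact}
The group $C(X,\Phi)\rtimes D'$ is finitely presented.
\end{thm}
Groups of locally constant functions on a Cantor set also occur in generalizations of Thompson's groups; compare \cite{Tan16}. The acting group there is not solvable.
\begin{proof}
Let $M=C(X,W)$. By Theorem~\ref{thm:exp}, applied with the pair $(1,k)$, the group $M\rtimes D'$ is finitely presented. Hence so is the amalgam $(M*M)\rtimes D'$. We write $m'$ and $m''$ for the two copies of $m\in M$.

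Let $a_1,\ldots,a_r$ generate the module $A$. A \emph{model} is a pair of clopen sets
\[
O_1=\{\xi\mid\xi(a_i)=c_1\},\qquad O_2=\{\xi\mid\xi(a_i)=c_2\},\qquad c_1\ne c_2.
\]
For each of the finitely many models and all $w_1,w_2\in W$, add the relation that $(1_{O_1}w_1)'$ commutes with $(1_{O_2}w_2)''$. The result is a finitely presented group $N\rtimes D'$, and there is a natural equivariant map $N\to C(X,\Phi)$.

We claim that $m_1'$ and $m_2''$ commute in $N$ whenever $m_1$ and $m_2$ have disjoint supports.

First fix a model and $f,g\in A$. Let $\theta\in\{\sigma_1,\tau_1\}$, and let $w_1,w_2$ have different $\theta$-weights. Conjugating the added relation by a suitable $\iota(b)\theta(a)$ shows that $([f]1_{O_1}w_1)'$ commutes with $([g]1_{O_2}w_2)''$. By Corollary~\ref{cor:crit} this holds for all $w_1,w_2$. The functions $[f]$ span $C(X,k)$. So the claim holds if $m_1,m_2$ are supported in $O_1,O_2$, respectively. By conjugation it also holds if they are supported in $dO_1,dO_2$ for some $d\in D$.

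Now let $m_1,m_2$ have arbitrary disjoint supports $Y_1,Y_2$. Two distinct points of $X$ differ on some $da_i$. So the open sets $dO_1\times dO_2$ cover $Y_1\times Y_2$, and finitely many of them suffice by compactness. Partition $Y_1$ and $Y_2$ according to membership in the finitely many sets $dO_1,dO_2$ that occur. Then every product of a part of $Y_1$ with a part of $Y_2$ lies in one of the sets $dO_1\times dO_2$. Writing $m_1$ and $m_2$ as the sums of their restrictions to the parts proves the claim.

For a clopen set $Y$ define $\eta_Y:\Phi\to N$ by $w'\mapsto(1_Yw)'$ and $w''\mapsto(1_Yw)''$. If $Y_1$ and $Y_2$ are disjoint, then the images of $\eta_{Y_1}$ and $\eta_{Y_2}$ commute by the claim. Their pointwise product is therefore a homomorphism. It equals $\eta_{Y_1\cup Y_2}$, since the two agree on generators.

So each finite clopen partition $\mathcal P$ of $X$ gives a homomorphism $\Phi^{\mathcal P}\to N$, and these are compatible with refinement. Their direct limit is a homomorphism $C(X,\Phi)\to N$ inverse to the natural map.
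\end{proof}

\section{Extensions by wreath products}

This section contains the induction that gives Theorem~\ref{thma:main}.

\begin{thm}\label{thm:step}
Let $S\le D$ and $a_0\in A$ be such that the family $(sa_0)_{s\in S}$ is linearly independent. Let $B=\langle b\rangle$ be cyclic. Then there is an admissible pair $(D^+,A^+)$ with $\dl(D^+)\le\dl(D)+5$ such that $D^+$ contains $B\wr S$, and some vector of $A^+$ has trivial stabilizer in $B\wr S$.
\end{thm}
\begin{proof}
We first pass to a solvable quotient of the group in Theorem~\ref{thm:compact}. Then we build a module for it over the ring $R$ of Proposition~\ref{prop:val}.

\emph{Step 1: a metabelian quotient of $\Phi$.}
Let $L_0=B\wr\langle\alpha\rangle$, where $\alpha$ has order $\ell$. Regard $b$ as an element of the copy of $B$ with index $0\in\ZZ/\ell$. The dual space $\Omega=W^*$ is a finite $K$-set, so $K$ acts on $L_0^\Omega$ by permuting coordinates. Define a $K$-equivariant homomorphism $\pi:\Phi\to L_0^\Omega$ by
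\[
\pi(w')(\omega)=\alpha^{\omega(w)},\qquad \pi(w'')(\omega)=b\,\alpha^{\omega(w)}b^{-1}.
\]
Its image $L$ is metabelian. It is also finitely generated and virtually abelian, hence finitely presented.

Choose $w_0\in W$ and $\omega_0\in\Omega$ with $\omega_0(w_0)=1$, and put $\beta=w_0''(w_0')^{-1}\in\Phi$. Then
\begin{equation}\label{eq:beta}
\pi(\beta)(\omega)=b\cdot\alpha^{\omega(w_0)}b^{-1}\alpha^{-\omega(w_0)}.
\end{equation}
Let $n=|B|$ if $B$ is finite, and $n=0$ otherwise. By \eqref{eq:beta} we have $\pi(\beta)^n=1$.

\emph{Step 2: the group $D^+$.}
Let $O=\{\xi\in X\mid\xi(a_0)=1\}$. Let $J$ be the normal closure in $C(X,\Phi)\rtimes D'$ of $\beta_O^n$ and of the constant functions $r_X$ with $r\in\ker\pi$. Since $L$ is finitely presented, $J$ is the normal closure of a finite set. Put $\Gamma=C(X,\Phi)/J$. Then $\Gamma\rtimes D'$ is finitely presented by Theorem~\ref{thm:compact}.

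We have $J\le C(X,\ker\pi)$. For $r\in\ker\pi$, $g\in\Phi$ and clopen sets $Y,Z$,
\[
[r_Y,g_Z]=[r_X,g_{Y\cap Z}]\in J.
\]
So $\Gamma$ is a central extension of $C(X,L)$, and $\dl(\Gamma)\le3$.

Let $P^\sharp$ be a second copy of $P$, and let $(T,R)$ be the pair of Proposition~\ref{prop:val} in characteristic $\ell$. Define
\[
D^+:=\Bigl(\bigl((\Gamma\rtimes P)\times P^\sharp\bigr)\rtimes D\Bigr)\times T.
\]
Then $\dl(D^+)\le\dl(D)+5$.

To see that $D^+$ is finitely presented, form the amalgam of $\Gamma\rtimes D'$ and $(P\times P^\sharp)\rtimes D$ over $D'$. It is finitely presented by Lemma~\ref{lem:products}. The finitely many constants $w'_X,w''_X$ are centralized by $D$, and $P^\sharp$ is generated by finitely many $D$-orbits. So finitely many further relations make $P^\sharp$ commute with these constants. Then $P^\sharp$ also commutes with their $P$-conjugates, which generate $\Gamma$ by \eqref{eq:action}. This gives a finite presentation of the first direct factor of $D^+$.

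The elements $s\beta_Os^{-1}=\beta_{sO}$, for $s\in S$, commute with each other because they take values in $\langle\beta\rangle$. Their $n$th powers are trivial in $\Gamma$. So $b\mapsto\beta_O$ and the inclusion $S\le D$ define a homomorphism $B\wr S\to D^+$.

\emph{Step 3: the module $A^+$.}
If $B$ is infinite, let $E_0=R$, with $b$ acting as multiplication by $t$. If $B$ is finite, let $E_0=R[B]$. The group $L_0$ acts on $E_0^\ell$, with $\alpha$ permuting the summands. Hence $L_0^\Omega\rtimes K$ acts $R$-linearly on
\[
E:=(E_0^\ell)^\Omega.
\]
This is a free $R$-module of finite rank, so $(T,E)$ is admissible.

Put $A^+=C(X,W\otimes E)$. The group $D^+$ acts on $A^+$ as follows:
\begin{itemize}
\item $\Gamma\rtimes P$ acts pointwise on the factor $E$, through $C(X,L\rtimes K)$;
\item $P^\sharp$ acts pointwise on the factor $W$, as in \eqref{eq:action};
\item $D$ acts through $X$, and $T$ acts by scalars.
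\end{itemize}

Let $D_0=(P^\sharp\rtimes D)\times T$. The pair $(D_0,A^+)$ is admissible by Theorem~\ref{thm:exp}. Let $C\le D_0$ be the product of $T$ with the central factor $A$ of $P^\sharp$. Then $A^+$ is a finitely generated $C$-module. So for each $j$ the group $\Heis((A^+)^j)$ is generated by finitely many $C$-orbits. Moreover, $D^+$ is generated by $D_0$ and finitely many elements of $\Gamma\rtimes P$, and these centralize $C$. By Lemma~\ref{lem:enlarge} the pair $(D^+,A^+)$ is admissible.

\emph{Step 4: a vector with trivial stabilizer.}
Let $e\in E$ be the element $1\in E_0$ in the summand with indices $\omega_0$ and $0$. By \eqref{eq:beta}, $\pi(\beta)$ acts on this summand as $b$. Hence
\begin{equation}\label{eq:free}
\pi(\beta)^je\in ke\quad\text{implies}\quad b^j=1.
\end{equation}

Let $m=[a_0]\otimes w_0\otimes e\in A^+$. Suppose that $\gamma=\bigl(\prod_s sb^{j_s}s^{-1}\bigr)s_1\in B\wr S$ fixes $m$. Evaluating at $\xi\in X$ gives
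\[
\zeta^{\xi(s_1a_0)}\,\pi(\beta)^{j(\xi)}e=\zeta^{\xi(a_0)}e,\qquad\text{where }\ j(\xi)=\sum_{s:\ \xi(sa_0)=1}j_s.
\]
By \eqref{eq:free} we have $b^{j(\xi)}=1$ for all $\xi$. Given $s\in S$, linear independence provides a point $\xi$ that takes the value $1$ on $sa_0$ and the value $0$ on the other members of the family. So $b^{j_s}=1$. It follows that $\xi(s_1a_0)=\xi(a_0)$ for all $\xi$, and therefore $s_1=1$.

Thus $\gamma=1$. In particular, the homomorphism $B\wr S\to D^+$ is injective.
\end{proof}

\begin{thm}\label{thm:main}
Let $B_1,B_2,\ldots$ be cyclic groups. Put $S_0=1$ and $S_d=B_d\wr S_{d-1}$. Then $S_d$ embeds in a finitely presented solvable group of derived length at most $7d$.
\end{thm}
\begin{proof}
We show by induction that there is an admissible pair $(D,A)$ with $S_d\le D$ and $\dl(D)\le7d$, together with a vector $a\in A$ whose stabilizer in $S_d$ is trivial. This suffices, since $D$ is finitely presented by Lemma~\ref{lem:products}. For $d=0$ take $(1,\FF_5)$.

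Suppose that $(D,A)$ and $a$ are given for $S_d$. Choose a good prime $\ell$ that is congruent to $1$ modulo the characteristic of $A$. By Theorem~\ref{thm:exp}, applied with the pair $(1,\FF_\ell)$, the pair $(D',\FF_\ell[A]\otimes W)$ is admissible. For $0\ne w\in W$, the vectors $s([a]\otimes w)=[sa]\otimes w$ with $s\in S_d$ are linearly independent.

Now apply Theorem~\ref{thm:step} to this new pair and to $B=B_{d+1}$, using a good prime congruent to $1$ modulo $\ell$. The two steps increase the derived length by at most $2+5$.
\end{proof}

\section{Free solvable groups}

It remains to establish Theorem~\ref{thma:free}.

We use the Magnus embedding \cite{Mag39}: if $F$ is a free group and $N\trianglelefteq F$, then $F/[N,N]$ embeds in $(F/[F,F])\wr(F/N)$. Put $Z_0=1$ and $Z_d=\ZZ\wr Z_{d-1}$.

\begin{lem}\label{lem:magnus}
Let $F$ be free of countably infinite rank, and let $d\ge0$.
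\begin{enumerate}
\item The group $F/F^{(d)}$ embeds in $Z_{d+1}$ as a subgroup of infinite index.
\item Every subgroup of finite index in $Z_d$ contains a copy of $Z_d$.
\end{enumerate}
\end{lem}
\begin{proof}
Both claims are clear for $d=0$, and we argue by induction.

For claim 1, suppose that $S=F/F^{(d)}$ has infinite index in $Z_{d+1}$. Then $\ZZ[Z_{d+1}]$ is a free $\ZZ[S]$-module of countably infinite rank. So the subgroup $\ZZ[Z_{d+1}]\rtimes S$ of $Z_{d+2}$ is isomorphic to $(F/[F,F])\wr S$. It has infinite index, and it contains $F/F^{(d+1)}$ by the Magnus embedding.

For claim 2, let $H$ have finite index in $Z_{d+1}=\ZZ[Z_d]\rtimes Z_d$. Then $H$ contains $j\ZZ[Z_d]$ for some $j\ge1$. By induction $H\cap Z_d$ contains a copy $S$ of $Z_d$. So $H$ contains $j\ZZ[S]\rtimes S\cong Z_{d+1}$.
\end{proof}

\begin{thm}\label{thm:free}
Let $G_d$ be a finitely presented solvable group containing $Z_{d+1}$, as given by Theorem~\ref{thm:main}. Then $G_d$ has the three properties listed in Theorem~\ref{thma:free}.
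\end{thm}
\begin{proof}
By Lemma~\ref{lem:magnus}, every subgroup $H$ of finite index in $G_d$ contains $F/F^{(d)}$. Hence every countable solvable group of derived length at most $d$ is a quotient of a subgroup of $H$. Taking $H=G_d$ gives properties 1 and 2.

The iterated wreath product of $d$ cyclic groups of distinct prime orders has derived length $d$ and Fitting length $d$. Fitting length does not increase on passing to subgroups or quotients. So $H$ has Fitting length at least $d$, which is property 3.
\end{proof}

\end{document}
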